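# Supersingular curves of genus six, seven and eight exist in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be odd and $5\le g\le 8$. We prove that the supersingular locus of $\mathcal M_g$ in characteristic $p$ has a component of the expected dimension. It follows that every symmetric Newton polygon of genus at most $8$ occurs for a smooth curve in every odd characteristic. It also follows that smooth supersingular curves of each genus $g\le 8$ exist in every characteristic. The proof smooths a chain of supersingular elliptic curves along a branch of the supersingular locus determined by a Hermitian flag over $\mathbb F_{p^2}$.

## 1. Introduction

Let $k=\overline{\mathbb F}_p$. A curve over $k$ is *supersingular* if its Jacobian is isogenous to a product of supersingular elliptic curves. A long-standing question asks whether there is a smooth supersingular curve of genus $g$ for every $g$ and $p$ [P3, Question 4.23]. More generally, one asks which Newton polygons occur for smooth curves.

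### Previous results

Supersingular curves are known to exist in the following cases.

- For $p=2$ and all $g$, by van der Geer and van der Vlugt [GV].
- For $g\le 3$ and all $p$, by work of Deuring, Serre and Oort; see [P3].
- For $g=4$ and all $p$, by Kudo, Harashita and Senda [KHS].
- For $g=5$ and $p\equiv3\pmod 4$, by Booher and Pries [BP1]. The very recent preprint [G5] treats $g=5$ for all odd $p$.

For $g=6,7,8$, to my knowledge, existence was known only under restrictions on $p$. Abelian covers of $\mathbb P^1$ with three branch points give sets of primes of density $507/512$, $3/4$ and $1023/1024$ respectively [BP2, Sch]. See [LMPT] for constructions from special families, which also need congruence conditions.

For general polygons, Pries [P2] proved that every polygon of $p$-rank at least $g-4$ occurs in every characteristic, along with some further polygons. In particular all polygons occur for $g\le4$.

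### New results

A *symmetric Newton polygon of genus $g$* is a lower convex polygon $\xi$ from $(0,0)$ to $(2g,g)$, with integral break points and slopes in $[0,1]$, in which $s$ and $1-s$ have the same multiplicity. Put
$$c(\xi)=\sum_{i=1}^g\lceil \xi(i)\rceil .$$
This is the codimension of its stratum in the moduli space $\mathcal A_g$ of principally polarized abelian varieties. For the supersingular polygon it equals $c_g=\lfloor (g+1)^2/4\rfloor$. The expected dimension of the supersingular locus of $\mathcal M_g$ is therefore:

| $g$ | 5 | 6 | 7 | 8 | $\ge 9$ |
|---|---|---|---|---|---|
| $3g-3-c_g$ | 3 | 3 | 2 | 1 | negative |

**Theorem 1.** *Let $p$ be odd and $5\le g\le 8$.*

1. *The supersingular locus of $\mathcal M_g$ over $k$ has an irreducible component of dimension $3g-3-c_g$ whose general member has $a$-number $1$.*
2. *For every symmetric Newton polygon $\xi$ of genus $g$, the locus of smooth curves with Newton polygon exactly $\xi$ is non-empty. It has a component of dimension $3g-3-c(\xi)$.*

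**Corollary 2.** *For every prime $p$ and every $g\le 8$ there is a smooth supersingular curve of genus $g$ over $\overline{\mathbb F}_p$.*

**Corollary 3.** *Let $p$ be odd and let $g$ be arbitrary. Every symmetric Newton polygon of genus $g$ and $p$-rank at least $g-8$ occurs for a smooth curve over $\overline{\mathbb F}_p$.*

Corollary 2 settles the supersingular question in every genus where the expected dimension is non-negative. Oort conjectured that the sum of two polygons that occur also occurs [O3, Conjecture 8.5.7]. For odd $p$, Corollary 3 proves this whenever the total genus exceeds the total $p$-rank by at most $8$.

### The method

Our method has a parallel in the treatment of superspecial points by Terakado, Xue and Yu [TXY, §§2.2, 4.3, 5.1]. They descend a superspecial point to $\mathbb F_{p^2}$. They then read off its position in the supersingular fibre of a Shimura curve from $\mathbb F_{p^2}$-linear data on its Lie algebra.

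We work at $E^g$, where $E$ is a supersingular elliptic curve. Here the data are self-dual flags in the Hermitian space $\mathbb F_{p^2}^g$. Each flag gives a smooth branch of the supersingular locus through $E^g$ (§3). For $g=2$ these are Koblitz's $p+1$ branches [Ko]. Triangular normal forms of the kind we use also appear in Harashita's work [Ha].

The point $E^g$ is also the Jacobian of a chain of $g$ copies of $E$. Smoothing the chain produces tridiagonal symmetric matrices to first order. Moving the attaching points produces the next diagonal to second order (§4). This is an algebraic version of the classical degeneration formulas for period matrices [Fay].

The problem thus reduces to transversality between a branch and the space of five-diagonal matrices (§5). We verify this by hand in §6.

## 2. Notation and quoted results

In §§2–6, $p$ is odd. We write $\sigma$ for the Frobenius of Witt vectors, and $\bar a=\sigma(a)=a^p$ for $a\in\mathbb F_{p^2}$.

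**(A) Newton strata** ([O1, §3], [O2]). Let $W_\xi\subset\mathcal A_g$ be the reduced closed locus where the Newton polygon lies on or above $\xi$. It has pure codimension $c(\xi)$, and it is smooth at every point of $a$-number at most $1$. We write $S_g$ for the supersingular locus. It is contained in every $W_\xi$.

**(B) Displays** ([NO], [O1, §1], [Z]). Fix a supersingular elliptic curve $E$ over $k$. Its covariant Dieudonné module has a symplectic basis $X,Y$ with $\mathsf FX=Y=-\mathsf VX$. Give $E^g$ the product polarization, and write $X=(X_1,\dots,X_g)$ and $Y=(Y_1,\dots,Y_g)$.

Let $R$ be a complete Noetherian local $k$-algebra with residue field $k$. Let $\Theta$ be a symmetric $g\times g$ matrix over $W(R)$ that maps to zero over $W(k)$. The display
$$\mathsf FX=X\Theta+Y,\qquad Y=-\mathsf VX \tag{1}$$
defines a principally polarized deformation of $E^g$ over $R$. The Dieudonné modules of its geometric fibres are given by the same formulas. The universal deformation is obtained from
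$$R_g=k[[\tau_{ij}:1\le i\le j\le g]],\qquad \Theta=([\tau_{ij}]),\qquad \tau_{ji}=\tau_{ij},$$
where brackets denote Teichmüller lifts.

Two facts follow at once from (1).

- The $a$-number of a fibre of the universal deformation is $g-\operatorname{rank}\tau$.
- A product of deformations of complementary sets of factors has block diagonal $\tau$. The blocks are the coordinates of the two deformations.

We identify the tangent space of $\operatorname{Spec}R_g$ at the origin with the space $\mathrm{Sym}_g$ of symmetric matrices over $k$, viewed as bilinear forms on $k^g$.

**(C) Stable curves** ([DM], [Kn]). The universal deformation ring of a stable curve of genus $g$ is a power series ring in $3g-3$ variables. These variables can be chosen to include a smoothing parameter for each node. If forgetting a marked point contracts a rational bridge whose nodes have parameters $r,r'$, the resulting node has parameter $rr'$ up to a unit.

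The Torelli map extends to the stack $\mathcal M_g^{\rm ct}$ of curves of compact type. For $g=2$ it is an isomorphism on deformation spaces, the inverse being given by the theta divisor.

## 3. Supersingular branches through $E^g$

Give $\mathbb F_{p^2}^g$ the Hermitian form $\langle v,w\rangle=\sum v_i\bar w_i$. A *self-dual flag* is a complete flag $\mathcal F_1\subset\dots\subset\mathcal F_g$ of $\mathbb F_{p^2}$-subspaces with $\mathcal F_i^\perp=\mathcal F_{g-i}$. Put
$$L_{\mathcal F}=\{\beta\in \mathrm{Sym}_g:\ \beta(\mathcal F_i,\mathcal F_j)=0\text{ whenever } i+j\le g+1\}.$$
This space has dimension $\lfloor g^2/4\rfloor$ and codimension $c_g$.

**Proposition 4.** *For each self-dual flag $\mathcal F$ there is a regular closed subscheme $\mathcal S_{\mathcal F}\subset\operatorname{Spec}R_g$ with tangent space $L_{\mathcal F}$, over which all fibres are supersingular.*

*Proof.* Choose a basis $f_1,\dots,f_g$ adapted to $\mathcal F$, and let $U_0$ be the matrix with columns $\bar f_i$. The Hermitian matrix $U_0^t\bar U_0$ has zero $(i,j)$ entry for $i+j\le g$. Lift it to a Hermitian matrix $G$ over $W(\mathbb F_{p^2})$ with the same property. By Hensel's lemma, $U_0$ lifts to $U\in\mathrm{GL}_g(W(\mathbb F_{p^2}))$ with $U^t\sigma(U)=G$.

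Let $s=(s_{ij})$ be the symmetric matrix whose entries are indeterminates for $i+j\le g$ and zero otherwise. Let $[s]$ be its entrywise Teichmüller lift. Apply (B) over $k[[s]]$ with $\Theta=U[s]U^t$. This gives a morphism $\operatorname{Spec}k[[s]]\to\operatorname{Spec}R_g$.

On a square-zero ideal in a $k$-algebra, the Teichmüller map is additive and $W(k)$-linear. So the tangent map of our morphism is $s\mapsto U_0sU_0^t$. This is the bilinear form
$$(v,w)\longmapsto\sum_{i+j\le g}s_{ij}\langle v,f_i\rangle\langle w,f_j\rangle .$$
If $v\in\mathcal F_a$ and $w\in\mathcal F_b$, a non-zero term needs $i\ge g+1-a$ and $j\ge g+1-b$, hence $a+b\ge g+2$. So the image lies in $L_{\mathcal F}$. The tangent map is injective, so by dimension its image equals $L_{\mathcal F}$. The morphism is therefore a closed immersion, and we let $\mathcal S_{\mathcal F}$ be its image.

On a geometric fibre, (1) gives $(\mathsf F+\mathsf V)X=X\Theta$. Put $X'=XU$. Since $\sigma^2(U)=U$,
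$$(\mathsf F+\mathsf V)X'=X\Theta\,\sigma(U)=X'\,[s]G .$$
A term $[s_{il}]G_{lj}$ vanishes unless $g+1-j\le l\le g-i$. Thus $[s]G$ is strictly upper triangular.

The vectors $X'_j,\mathsf VX'_j$ form a basis of the Dieudonné module, and those with $j\le i$ span an $\mathsf F$-stable submodule. On the $i$-th graded piece we have $\mathsf FX_i'=-\mathsf VX'_i$ and $\mathsf F(\mathsf VX_i')=pX_i'$. Hence all slopes equal $1/2$. ∎

## 4. The Torelli map near a chain of elliptic curves

Let $g\ge3$. Choose $Q_2,\dots,Q_{g-1}\in E(k)\smallsetminus\{0\}$ and put $Q_1=0$. Take copies $E_1,\dots,E_g$ of $E$ and glue $Q_i\in E_i$ to $0\in E_{i+1}$. The resulting stable curve $C_Q$ has Jacobian $E^g$.

Let $A$ be the universal deformation ring of $C_Q$, and let $t_1,\dots,t_{g-1}$ be the smoothing parameters of its nodes. The Torelli map gives a homomorphism $R_g\to A$. We also write $\tau_{ij}$ for the images in $A$.

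**Proposition 5.**

1. *For $i<j$, the product $t_it_{i+1}\cdots t_{j-1}$ divides $\tau_{ij}$. The quotient $\tau_{i,i+1}/t_i$ is a unit.*
2. *We have $A=k[[\tau_{ii},\ \tau_{i,i+1},\ z_2,\dots,z_{g-1}]]$ for suitable elements $z_i$.*
3. *For $2\le i\le g-1$ put*
$$\varphi_i=\frac{\tau_{i-1,i+1}}{\tau_{i-1,i}\,\tau_{i,i+1}}\in A .$$
*Given any $\gamma_2,\dots,\gamma_{g-1}\in k$, the points $Q_i$ can be chosen so that the elements $\varphi_i-\gamma_i$ form a system of parameters of $A/(\tau_{ii},\tau_{i,i+1})=k[[z]]$.*

*Proof.* (1) Modulo $t_m$ the $m$-th node persists, so the Jacobian is a product. By (B), $t_m$ divides $\tau_{ij}$ whenever $i\le m<j$. The $t_m$ are distinct primes of the factorial ring $A$, so their product divides $\tau_{ij}$.

Modulo all $t_m$ with $m\ne i$, the family contains a deformation of the genus two curve $E_i\cup E_{i+1}$. Its node parameter is $t_i$, and its off-diagonal coordinate is $\tau_{i,i+1}$. In the universal genus two deformation, $\tau_{12}$ is divisible by the node parameter. By (C) it is not in the square of the maximal ideal, so the quotient is a unit. Hence $\tau_{i,i+1}/t_i$ is a unit.

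(2) The ring $A/(t_1,\dots,t_{g-1})$ parametrizes deformations of the pointed components. Here $\tau_{ii}$ is the deformation parameter of $(E_i,0)$. Each inner component has one more parameter $z_i$, which moves $Q_i$. Together with (1), this proves (2). It also identifies $k[[z]]$ with the completed local ring of $(E\smallsetminus\{0\})^{g-2}$ at $(Q_i)$.

(3) First let $g=3$. Put
$$\mathcal N=\mathcal M_3^{\rm ct}\times_{\mathcal A_3}\operatorname{Spec}R_3 .$$
At a $k$-point over the origin, the completed local ring of $\mathcal N$ is the deformation ring of the corresponding curve.

As $Q_2$ varies, the chains extend to a family of stable curves over all of $E$ with constant Jacobian $E^3$. The fibre over $0$ is a rational curve with three elliptic tails. This family defines a morphism $E\to\mathcal N$. By (1), the rational function $\tau_{13}/(\tau_{12}\tau_{23})$ on $\mathcal N$ is regular along the image of $E\smallsetminus\{0\}$. It therefore pulls back to a regular function $\varphi$ on $E\smallsetminus\{0\}$.

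We claim that $\varphi$ has a pole at $0$. Let $r_1,r_2,r_3$ be the node parameters of the curve with three tails, and let $\{i,j,l\}=\{1,2,3\}$. As in (1), $r_ir_j$ divides $\tau_{ij}$. Modulo $r_l$, we can remove the $l$-th tail and contract the rational bridge. This gives a deformation of $E_i\cup E_j$ with node parameter $r_ir_j$. By the genus two case, $\tau_{ij}/(r_ir_j)$ is a unit. Hence
$$\frac{\tau_{12}\tau_{23}}{\tau_{13}}=r_2^2\cdot(\text{unit}).$$
This function is regular and vanishes at the image of $0$, which proves the claim. Since $0$ is its only pole, $\varphi:E\smallsetminus\{0\}\to\mathbb A^1$ is finite and surjective.

For general $g$, set $t_m=0$ for $m\ne i-1,i$ and consider the deformation of the subchain $E_{i-1}\cup E_i\cup E_{i+1}$. By (B), the image of $\varphi_i$ in $k[[z]]$ is the germ of $\varphi$ at $Q_i$, a non-constant power series in $z_i$. Now choose $Q_i$ with $\varphi(Q_i)=\gamma_i$. ∎

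## 5. A smoothing criterion

Let
$$P=\{\beta\in\mathrm{Sym}_g:\ \beta_{ij}=0\text{ for }|i-j|\ge3\}.$$
This space has dimension $3g-3$. Call $T\in\mathrm{Sym}_g$ a *Jacobi matrix* if $T_{ij}=0$ for $|i-j|\ge2$ and every $T_{i,i+1}$ is non-zero.

**Proposition 6.** *Suppose there is a self-dual flag $\mathcal F$ such that $L_{\mathcal F}$ contains a Jacobi matrix $T$ and $P+L_{\mathcal F}=\mathrm{Sym}_g$. Then the supersingular locus of $\mathcal M_g$ has an irreducible component of codimension $c_g$ whose generic point has $a$-number $1$.*

*Proof.* Write $c=c_g$, and scale $T$ so that $T_{12}=1$.

**Step 1: choice of the chain.** Let $f=(f_1,\dots,f_c)$ generate the ideal of $\mathcal S_{\mathcal F}$. Write
$$f=\ell+q+(\text{terms of degree}\ge3),$$
with $\ell$ linear and $q$ quadratic. The map $\ell:\mathrm{Sym}_g\to k^c$ is surjective with kernel $L_{\mathcal F}$.

Let $P_0=\{\beta\in P:\beta_{12}=0\}$. Since $P=P_0\oplus kT$ and $\ell(T)=0$, the hypothesis gives $\ell(P_0)=k^c$. Choose $Z^0\in P_0$ with
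$$\ell(Z^0)=-q(T).$$
Choose the chain $C_Q$ as in Proposition 5(3), with
$$\gamma_i=\frac{Z^0_{i-1,i+1}}{T_{i-1,i}\,T_{i,i+1}}.$$

**Step 2: a blow-up.** Put $\epsilon=\tau_{12}$. For each pair $i\le j\le i+1$ other than $(1,2)$, introduce a variable $w_{ij}$. Let $A'$ be the quotient of $A[w]$ by the relations
$$\tau_{ij}=\epsilon T_{ij}+\epsilon^2(Z^0_{ij}+w_{ij}).$$
Then $A'[1/\epsilon]=A[1/\epsilon]$. The completion of $A'$ at the maximal ideal $(\epsilon,w,z)$ is
$$B=k[[\epsilon,w,z]],$$
which has dimension $3g-3$. In particular $B[1/\epsilon]$ is flat over $A$.

By Proposition 5(1), over $B$ we can write
$$\tau=\epsilon T+\epsilon^2Z$$
for a symmetric matrix $Z$ with entries in $B$ and $Z_{12}=0$. Modulo $\epsilon$, the entries $Z_{ij}$ with $|i-j|\ge 3$ vanish, and
$$Z_{i-1,i+1}-Z^0_{i-1,i+1}\equiv T_{i-1,i}T_{i,i+1}(\varphi_i-\gamma_i).$$
So modulo $\epsilon$ the matrix $Z-Z^0$ lies in $P_0\otimes B/\epsilon B$. By Proposition 5(3), its $3g-4$ coordinates form a system of parameters of $B/\epsilon B=k[[w,z]]$.

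**Step 3: a smooth supersingular curve.** Since $\ell(T)=0$, we have $f(\tau)=\epsilon^2f'$ with $f'\in B^c$, and
$$f'\equiv\ell(Z)+q(T)=\ell(Z-Z^0)\pmod\epsilon .$$
The components of $\ell$ are linearly independent on $P_0$. Hence $\epsilon,f'_1,\dots,f'_c$ is part of a system of parameters of the regular local ring $B$.

Let $\mathfrak P$ be a minimal prime over $(f')$. It has height $c$ and does not contain $\epsilon$. Each $t_i$ is a unit times $\epsilon$ in $B$, so the curve at $\mathfrak P$ is smooth. Its Jacobian lies on $\mathcal S_{\mathcal F}$, so it is supersingular.

Deleting the first column and last row of $T$ leaves a triangular matrix with non-zero diagonal. The corresponding minor of $\tau$ is therefore $\epsilon^{g-1}$ times a unit. By (B), the $a$-number at $\mathfrak P$ is at most $1$. It is exactly $1$ because the curve is not ordinary.

**Step 4: the codimension.** Let $\mathfrak q$ be the image of $\mathfrak P$ in $\operatorname{Spec}R_g$. By (A), $S_g$ is smooth of codimension $c$ at the corresponding point. By excellence, $\operatorname{Spec}R_g\to\mathcal A_g$ is flat with geometrically regular fibres. So the preimage of $S_g$ is regular of codimension $c$ at $\mathfrak q$. It contains the irreducible codimension $c$ subscheme $\mathcal S_{\mathcal F}$, and hence equals it near $\mathfrak q$.

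Consequently the supersingular locus of $\operatorname{Spec}B_{\mathfrak P}$ is $V(f')$, which is the closed point.

Let $x$ be the image of $\mathfrak P$ in an étale chart of $\mathcal M_g^{\rm ct}$ at $C_Q$. By Step 2, the local homomorphism $\mathcal O_x\to B_{\mathfrak P}$ is flat. By going-down, no proper generization of $x$ is supersingular, so $x$ is a generic point of the supersingular locus. The closed fibre of this homomorphism consists of supersingular points, so it has dimension zero. Therefore $\dim\mathcal O_x=\dim B_{\mathfrak P}=c$. ∎

## 6. Construction of the flags

In this section rows and columns are numbered from $0$ to $g-1$.

Let $d=(d_0,\dots,d_{g-1})$ be a sequence in $\mathbb F_{p^2}$ with $d_0=1$ and with $d_j\in\mathbb F_p$ whenever $j\equiv g-1\pmod2$. Put $d_j=0$ for $j<0$, and define
$$K(d)=\bigl(\sigma^a(d_{g-1-a-b})\bigr)_{0\le a,b\le g-1}.$$
This matrix is Hermitian. It has ones on the antidiagonal and zeros below it. Let $D_m(d)$ be its leading principal $m\times m$ minor. Call $d$ *regular* if every $D_m(d)$ is non-zero.

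**Lemma 7.** *Let $d$ be regular and put $n=g-2$. There is a self-dual flag $\mathcal F$ such that $L_{\mathcal F}$ contains a Jacobi matrix, and $P\cap L_{\mathcal F}$ embeds in the solution space of the linear system*
$$v_a\,\sigma^b(d_{n-a-b})+u_a\,\sigma^b(d_{n-1-a-b})=v_b\,\sigma^a(d_{n-a-b})+u_b\,\sigma^a(d_{n-1-a-b}).\tag{$*_{ab}$}$$
*Here $a,b\ge0$ and $a+b\le n$, and the unknowns are $v_0,\dots,v_n,u_0,\dots,u_{n-1}\in k$.*

*Proof.* Take a Hermitian space over $\mathbb F_{p^2}$ with basis $y_0,\dots,y_{g-1}$ and $\langle y_a,y_b\rangle=K(d)_{ab}$. Since $d$ is regular and the norm map onto $\mathbb F_p$ is surjective, Gram–Schmidt gives an orthonormal basis $e_0,\dots,e_{g-1}$ with
$$\operatorname{span}(e_0,\dots,e_a)=\operatorname{span}(y_0,\dots,y_a)\quad\text{for all }a.$$
Use it to identify the space with $\mathbb F_{p^2}^g$. The flag
$$\mathcal F_i=\operatorname{span}(y_{g-i},\dots,y_{g-1})$$
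is self-dual, and
$$L_{\mathcal F}=\{\beta\in\mathrm{Sym}_g:\ \beta(y_a,y_b)=0\text{ for }a+b\ge g-1\}.$$

Let $\eta_j$ be the linear form $\langle\,\cdot\,,y_j\rangle$, extended to $k^g$, and put $\eta_j=0$ for $j\ge g$. Define a bilinear form $T$ by $T(\,\cdot\,,y_b)=\eta_{b+1}$, so that
$$T(y_a,y_b)=\sigma^a(d_{g-2-a-b}).$$
This form is symmetric: if $a+b$ is even then $\sigma^a=\sigma^b$ on $\mathbb F_{p^2}$, and if $a+b$ is odd the entry lies in $\mathbb F_p$. It clearly lies in $L_{\mathcal F}$.

For $a\le g-2$, the form $T(\,\cdot\,,e_a)$ is a combination of $\eta_1,\dots,\eta_{a+1}$ in which $\eta_{a+1}$ occurs. So it vanishes on $e_j$ for $j>a+1$ and does not vanish on $e_{a+1}$. Thus $T$ is a Jacobi matrix.

Now let $\beta\in P\cap L_{\mathcal F}$.

- Since $\beta\in P$, the form $\beta(y_a,\cdot\,)$ vanishes on $e_j$ for $j\ge a+3$. So it is a combination of $\eta_0,\dots,\eta_{a+2}$.
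- Since $\beta\in L_{\mathcal F}$, it vanishes on $y_b$ for $b\ge g-1-a$. So it is a combination of $\eta_{a+1},\dots,\eta_{g-1}$.

Hence $\beta(y_a,\cdot\,)=v_a\eta_{a+1}+u_a\eta_{a+2}$, and these coefficients determine $\beta$. Equation $(*_{ab})$ says that $\beta(y_a,y_b)=\beta(y_b,y_a)$. ∎

We use the following sequences. Here $r\in\mathbb F_p$, and $\alpha\in\mathbb F_{p^2}\smallsetminus\mathbb F_p$ satisfies $\alpha+\bar\alpha=1$. Put $N=\alpha\bar\alpha$.

| $g$ | $d$ | $h$ |
|---|---|---|
| 5 | $(1,0,1,0,-1)$ | $(1,0,-1,0,2)$ |
| 6 | $(1,0,1,0,-1,1)$ | $(1,0,-1,0,2,-1)$ |
| 7 | $(1,0,1,1,0,2,r)$ | $(1,0,-1,-1,1,0,-r)$ |
| 8 | $(1,0,1,1,\alpha,1,\bar\alpha,r)$ | $(1,0,-1,-1,\bar\alpha,1,2\alpha-\bar\alpha,-r)$ |

The auxiliary sequence $h$ is defined by $h_0=1$ and $\sum_{j=0}^m d_j\,\sigma^j(h_{m-j})=0$ for $1\le m\le g-1$.

**Lemma 8.** *For every odd $p$, the parameters can be chosen so that each of these sequences $d$ is regular.*

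*Proof.* The relations defining $h$ say that $K(d)^{-1}$ is $K(h)$ with its rows and columns reversed. Since $\det K(d)=\pm1$, Jacobi's theorem on complementary minors gives
$$D_{g-m}(d)=\pm D_m(h).$$
So only determinants of size at most $4$ are needed. Up to sign, the minors $D_1(d),\dots,D_{g-1}(d)$ are as follows.

- For $g=5$ they are $1,\,1,\,2,\,2$.
- For $g=6$ they are $1,\,1,\,1,\,4,\,1$.
- For $g=7$ they are $r,\ 4,\ r+4,\ 2r-1,\ r,\ r$. Take $r=1$ if $p\ne5$, and $r=2$ if $p=5$.

For $g=8$, the relevant leading blocks of $K(d)$ and $K(h)$ are
$$\begin{pmatrix} r&\bar\alpha&1&\alpha\\ \alpha&1&\bar\alpha&1\\ 1&\alpha&1&1\\ \bar\alpha&1&1&0\end{pmatrix},\qquad
\begin{pmatrix}-r&2\alpha-\bar\alpha&1\\ 2\bar\alpha-\alpha&1&\alpha\\ 1&\bar\alpha&-1\end{pmatrix}.$$
Using $\alpha+\bar\alpha=1$, we find that $D_1(d),\dots,D_7(d)$ are
$$r,\quad r-N,\quad (1-N)r-3N,\quad N^2-N+1-r,\quad (1+N)r+3N-1,\quad 2-9N-r,\quad -r .$$

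If $p\ge7$, take any $\alpha\notin\mathbb F_p$ of trace $1$. Each of these minors is a non-zero polynomial in $r$ of degree at most one, and the first and last have the same root. So at most six values of $r$ are excluded, and a suitable $r\in\mathbb F_p$ exists.

If $p=5$, let $\alpha$ be a root of the irreducible polynomial $x^2-x+1$, so $N=1$, and take $r=2$. The minors are $2,1,-3,-1,6,-9,-2$.

If $p=3$, let $\alpha$ be a root of the irreducible polynomial $x^2-x-1$, so $N=-1$, and take $r=1$. The minors are $1,2,5,2,-4,10,-1$. ∎

**Lemma 9.** *For the sequences $d$ in the table, the solution space of the system $(*)$ has dimension at most $3,3,2,1$ for $g=5,6,7,8$ respectively.*

*Proof.* In all four cases $d_0=d_2=1$, $d_1=0$ and $d_3\in\mathbb F_p$. The equations with $a+b=n$ and $a+b=n-1$ give
$$v_a=v_{n-a},\qquad u_a=u_{n-1-a}.\tag{2}$$
Given (2), the equations with $a+b=n-2$ and $a+b=n-3$ give
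$$v_{a+2}=v_a,\qquad u_{a+2}=u_a+d_3(v_a-v_{n-3-a}).\tag{3}$$
So a solution is determined by $v_0,v_1,u_0,u_1$.

*Case $g=5$, $n=3$.* By (2) and (3), $v_0=v_3=v_1$. The dimension is at most $3$.

*Case $g=6$, $n=4$.* Here $d_3=0$, so $u_0=u_3=u_1$. The dimension is at most $3$.

*Case $g=7$, $n=5$.* We have $v_0=v_5=v_1$. Equation $(*_{01})$ reads $u_0=u_1$. The dimension is at most $2$.

*Case $g=8$, $n=6$.* Equation $(*_{02})$ reads $\alpha v_0+u_0=\alpha v_2+u_2$, so $u_0=u_2$. Then (3) with $a=0$ gives $v_0=v_3=v_1$, so all the $v_a$ are equal. By (3) and (2), $u_0=u_5=u_1$. Finally $(*_{01})$ reads
$$v_0+\bar\alpha u_0=v_1+\alpha u_1 .$$
Since $\alpha\ne\bar\alpha$, we get $u_0=0$. The dimension is at most $1$. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** By Lemmas 7–9, there is a self-dual flag $\mathcal F$ such that $L_{\mathcal F}$ contains a Jacobi matrix and
$$\dim(P\cap L_{\mathcal F})\le 3g-3-c_g=\dim P-\operatorname{codim}L_{\mathcal F}.$$
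Hence $P+L_{\mathcal F}=\mathrm{Sym}_g$, and Proposition 6 gives (1).

For (2), choose a closed point $x$ of that component which has $a$-number $1$ and lies on no other component. By (A), $S_g\subset W_\xi\subset\mathcal A_g$ are all smooth at the Jacobian of $x$. So locally $W_\xi$ is defined by $c(\xi)$ equations, and $S_g$ is defined inside $W_\xi$ by $c_g-c(\xi)$ further equations.

Let $\mathcal Z$ be a component through $x$ of the preimage of $W_\xi$ in $\mathcal M_g$. The first set of equations gives $\dim\mathcal Z\ge3g-3-c(\xi)$. The second gives
$$\dim\mathcal Z\le(3g-3-c_g)+(c_g-c(\xi)).$$
So $\dim\mathcal Z=3g-3-c(\xi)$. This holds for every polygon $\xi$.

Suppose the generic polygon $\xi'$ of $\mathcal Z$ differs from $\xi$. Then $\xi'$ lies strictly above some break point of $\xi$, so $c(\xi')>c(\xi)$. But $\mathcal Z$ maps into $W_{\xi'}$, so $\dim\mathcal Z\le3g-3-c(\xi')$. This is a contradiction. ∎

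**Proof of Corollary 2.** Use Theorem 1 for odd $p$ and $5\le g\le8$. Use [GV] for $p=2$, and the results recalled in §1 for $g\le4$. ∎

**Proof of Corollary 3.** For $g\le8$, use Theorem 1 and [P2]. For $g>8$, the polygon is obtained from one of genus $8$ by adding ordinary slopes. We add them one pair at a time, by the gluing argument of Pries [P1].

Suppose the locus of smooth genus $g$ curves with polygon $\xi$ has a component of dimension $3g-3-c(\xi)$. Attach an ordinary elliptic curve to a general member. The resulting stable curve has polygon $\xi^+$, which is $\xi$ with one more slope $0$ and one more slope $1$. We have $c(\xi^+)=c(\xi)$.

Consider the locus with polygon $\xi^+$ in $\mathcal M_{g+1}^{\rm ct}$ near this curve. By (A) and the smoothness of $\mathcal A_{g+1}$, each of its components has dimension at least $3g-c(\xi)$. Its intersection with the boundary divisor has dimension
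$$(3g-3-c(\xi))+2=3g-1-c(\xi).$$
So each component has dimension exactly $3g-c(\xi)$ and contains smooth curves. Induction on $g$ completes the proof. ∎
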